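\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{hyperref}

\newtheorem{Theoreme}{Theorem}[section]
\newtheorem{Proposition}[Theoreme]{Proposition}
\newtheorem{Lemma}[Theoreme]{Lemma}
\newtheorem{Remarque}[Theoreme]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pK}{\mathbb{P}_K(n)}
\newcommand{\BK}{\mathsf{B}_K(n)}
\newcommand{\GK}{\mathcal{G}_K(n)}
\newcommand{\Area}{\mathsf{Area}}
\newcommand{\Dom}{\mathsf{Dom}}
\newcommand{\Leb}{\mathsf{Leb}}
\newcommand{\Vol}{\mathsf{Vol}}
\newcommand{\hs}{\mathsf{h}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\Z}{\mathsf{Z}}
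\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mb}{\bar\mu}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\AP}{AP}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Probability that $n$ points are in convex position in an arbitrary convex body:\\ Exact asymptotics.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}

We give an asymptotic equivalent of the probability $\pK$ that $n$ independent uniform points of $K$ are in convex position, valid for every planar convex body $K$. It is B\'ar\'any's main term multiplied by an explicit Brownian expectation. Such an equivalent was known only for polygons. We deduce the term of order $n^{1/5}$ of $\log\pK$ for every $K$, with an optimal remainder. For the disk we obtain
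$\pK\sim\sqrt3\,(2\pi^2e^2/n^2)^n\exp(-2\epsilon_0(3\pi^4n)^{1/5})$, which proves and sharpens a prediction of Hilhorst, Calka and Schehr. For polygons we recover Morin's asymptotics, and correct them in a degenerate case.

\section{Introduction}

A convex body is a compact convex subset of $\RR^2$ with non-empty interior. Given a convex body $K$, we write $\pK$ for the probability that $n$ independent uniform points of $K$ are the vertices of a convex $n$-gon. Let $\AP(E)$ be the affine perimeter of a convex set $E$ (see Section \ref{sec:gap}), and let $\AP^*(K)$ be its supremum over convex $E\subset K$. The general result on $\pK$ is the following.

\begin{Theoreme}[B\'ar\'any \cite{Bar97,Bar99}]\label{thm:barany}
For every convex body $K$, exactly one convex set $\Dom(K)\subset K$ has affine perimeter $\AP^*(K)$. Moreover $\pK=\BK\,e^{o(n)}$, where
\[\BK:=\left(\frac{e^2\AP^*(K)^3}{4\,\Area(K)\,n^2}\right)^n.\]
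\end{Theoreme}

Morin \cite{Mor1,Mor2} replaced the factor $e^{o(n)}$ by an equivalent when $K$ is a polygon. Our aim is to do so with no assumption on $K$.

\paragraph{Notation.} Both $\pK$ and $\BK$ are affine invariants, so we dilate $K$ to have $\AP^*(K)=1$. Let $\TT=\RR/\mathbb Z$, and let $\gamma:\TT\to\partial\Dom(K)$ be the parametrization by affine arc length, so that $\det(\gamma',\gamma'')=1$. We show in Section \ref{sec:gap} that
\begin{equation}\label{eq:mu}
\mathrm d\gamma''=-\gamma'\dd\mu
\end{equation}
for a finite positive measure $\mu$ on $\TT$, the \emph{affine curvature} of the limit shape. We write $\mb=\mu(\TT)$, and $k$ for the density of the absolutely continuous part of $\mu$. The room left between $\Dom(K)$ and $K$ is measured by
\[w(s):=\max_{x\in K}\det\big(x-\gamma(s),\gamma'(s)\big)\geq0,\]
which vanishes on $\supp\mu$. Finally, $b$ is a standard Brownian bridge on $[0,1]$, and $U(s):=\int_0^sb-s\int_0^1b$, a random $C^1$ function on $\TT$.

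\medskip
Here is the main result.

\begin{Theoreme}\label{thm:main}
For every convex body $K$, with $X_n:=\sqrt{6n}\,U+2nw$,
\[\pK\underset{n\to\infty}{\sim}\frac{\BK}{2\mb\sqrt{\pi n}}\;\EE\exp\left(-\int_\TT\big(X_n-\min X_n\big)\dd\mu\right).\]
\end{Theoreme}

\subsection{What is the next term in B\'ar\'any's theorem?}

Let $B$ be a standard Brownian motion and $Y(t)=1+\int_0^tB$. Lemma \ref{lem:spec} shows that the universal constant
\begin{equation}\label{eq:eps}
\epsilon_0:=-\lim_{T\to\infty}\frac1T\log\EE\left[e^{-\int_0^TY};\ Y>0\text{ on }[0,T]\right]
\end{equation}
exists and belongs to $(0,\infty)$. Set $\Theta(K):=\int_\TT k(s)^{2/5}\dd s$.

\begin{Theoreme}\label{thm:second}
For every convex body $K$,
\[\log\pK=\log\BK-\epsilon_0\,\Theta(K)\,(6n)^{1/5}+o(n^{1/5}).\]
\end{Theoreme}

The remainder cannot be improved in general.

\begin{Proposition}\label{prop:baire}
Let $(\varepsilon_n)$ be any positive sequence tending to $0$. For all $K$ outside a meagre set of convex bodies (for the Hausdorff distance), each of the inequalities
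\[\log\frac{\pK}{\BK}>-(\log n)^2,\qquad\log\frac{\pK}{\BK}<-\varepsilon_nn^{1/5}\]
holds for infinitely many $n$.
\end{Proposition}

The first inequality forces $\Theta(K)=0$. Taking $\varepsilon_n=n^{-1/10}$, we see that a typical convex body has no equivalent of the form $C\,\BK\,n^{-a}e^{-cn^{1/5}}$. The expectation in Theorem \ref{thm:main} therefore cannot be replaced by an expression of this kind for all $K$.

\subsection{The equivalent is explicit for ovals and for polygons}

\begin{Theoreme}\label{thm:smooth}
Assume that $\mu=k\dd s$ with $k$ positive and $C^1$. This is the case when $\partial K$ is $C^5$ with positive curvature and positive affine curvature. Then
\[\pK\sim\sqrt3\;\BK\exp\left(-\epsilon_0\,\Theta(K)\,(6n)^{1/5}\right).\]
For a disk or an ellipse, $k=4\pi^2$ and
\begin{equation}\label{eq:disk}
\PP_\bigcirc(n)\sim\sqrt3\left(\frac{2\pi^2e^2}{n^2}\right)^n\exp\left(-2\epsilon_0(3\pi^4n)^{1/5}\right).
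\end{equation}
\end{Theoreme}

Now let $K$ be a polygon. The set $\cT=\{w=0\}$ has one element for each side tangent to $\Dom(K)$. Hence $\mu=\sum_{j=1}^\kappa m_j\delta_{t_j}$, with $m_j>0$ and $t_1,\dots,t_\kappa\in\cT$ in cyclic order. Let $l_j$ be the length of the arc $[t_j,t_{j+1}]$ of $\TT$, indices being taken modulo $\kappa$. Define a symmetric matrix $Q$ and a number $\varpi\in(0,1]$ by
\[{}^tvQv=\sum_{j=1}^\kappa\frac4{l_j}\big(v_j^2+v_jv_{j+1}+v_{j+1}^2\big),\qquad
\varpi=\PP\big(U\geq U(t_1)\text{ on }\cT\ \big|\ U(t_1)=\dots=U(t_\kappa)\big).\]

\begin{Theoreme}\label{thm:polygon}
For every convex polygon $K$,
\[\pK\sim\frac{\sqrt3\;\varpi}{\sqrt{\det Q}\;\prod_{j=1}^\kappa m_jl_j^2}\cdot\frac{\BK}{(\pi n)^{\kappa/2}}.\]
\end{Theoreme}

For the triangle ($l_j=1/3$, $m_j=9$) and the square ($l_j=1/4$, $m_j=8$), this gives $\frac{\sqrt3}{108}(\pi n)^{-3/2}\BK$ and $\frac1{32}(\pi n)^{-2}\BK$, in agreement with Valtr's formulas.

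\begin{Remarque}
The power of $n$ stated in \cite{Mor2} is $-|\cT|/2$. It agrees with ours when every tangent side carries mass, and then $\varpi=1$. This can fail. Cut a corner off a triangle $\triangle$ along a line tangent to $\Dom(\triangle)$. The resulting quadrilateral has the same limit shape as $\triangle$, and all four of its sides are tangent to it. Here $\kappa=3$ and $\varpi=1/2$, so the correct power is $n^{-3/2}$ and not $n^{-2}$.
\end{Remarque}

We have no closed form for $\epsilon_0$. For bodies not covered by Theorems \ref{thm:smooth} and \ref{thm:polygon}, we evaluate the expectation of Theorem \ref{thm:main} only to the precision of Theorem \ref{thm:second}.

\subsection{A short history.}

The following works are the closest to ours.
\begin{enumerate}
\item[$\bullet$] Valtr \cite{Val95,Val96} computed $\pK$ for parallelograms and triangles, and Marckert \cite{Mar} gave a formula for the disk.
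\item[$\bullet$] B\'ar\'any, Rote, Steiger and Zhang \cite{BRSZ} computed the volume of the convex chains in a triangle and studied their fluctuations. Cutting a convex polygon into such chains is the method of \cite{Bar99,Mor1,Mor2}. We use it too, with a number of triangles that grows like a power of $n$.
\item[$\bullet$] Hilhorst, Calka and Schehr \cite{HCS} obtained the disk case of Theorem \ref{thm:main} by an expansion which they describe as non-rigorous. Using a trace formula of Gy\"orgyi, Moloney, Ozog\'any and R\'acz \cite{GMOR}, and assuming that the eigenvalue $\epsilon_0$ exists, they predicted the term $-2\epsilon_0(3\pi^4n)^{1/5}$ in \eqref{eq:disk}. The link with integrated Brownian motion is their idea. They also suggested that a term $n^{1/5}$ appears when the limit shape shares an arc with $\partial K$. By Theorem \ref{thm:second}, it appears exactly when $\mu$ is not singular.
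\item[$\bullet$] Bates and Sen \cite{BS} recently found the exponential order of the probability of a convex chain for non-uniform densities.
\end{enumerate}

\subsection{The ``gap function'' and its coordinates}\label{sec:gap}

Let $\uu(\theta)=(\cos\theta,\sin\theta)$. A compact convex set $E$ has support function $\hs_E(\theta)$ and length measure $\omega_E=\hs_E''+\hs_E$. We have $\int\hs_E\dd\omega_{E'}=\int\hs_{E'}\dd\omega_E$, and the length measures are exactly the finite nonnegative measures $\omega$ with $\int\uu\dd\omega=0$. The affine perimeter is $\AP(E)=\int\rho_E^{2/3}\dd\theta$, where $\rho_E$ is the density of the absolutely continuous part of $\omega_E$ (see \cite{Hug} for the equivalence with other definitions).

The next lemma is essentially known. The minimization in its proof is Petty's \cite{Pet}, the containment step is as in \cite{Lut}, and related descriptions of $\Dom(K)$ appear in \cite{BP,Sch}.

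\begin{Lemma}\label{lem:dual}
There are convex bodies $D\subset K$ and $\Lambda$, with $\lambda:=\hs_\Lambda>0$, such that $\omega_D=\lambda^{-3}\dd\theta$ and $\hs_K=\hs_D$ on $\supp\omega_\Lambda$. Any such pair satisfies $D=\Dom(K)$.
\end{Lemma}

\begin{proof}
Minimize $\int\lambda\dd\omega_K+\frac12\int\lambda^{-2}\dd\theta$ over nonnegative support functions $\lambda$. The first term is at least $c\max\lambda$, so a minimizer exists by Blaschke's selection theorem and Fatou's lemma. It is Lipschitz and $\int\lambda^{-2}<\infty$, hence it is positive.

Perturbing $\lambda$ into $\lambda+\varepsilon\hs_E$ gives $\int\hs_E\dd\omega_K\geq\int\hs_E\lambda^{-3}\dd\theta$ for all $E$. Taking for $E$ a point shows that $\lambda^{-3}\dd\theta=\omega_D$ for some body $D$. Then $\int(\hs_K-\hs_D)\dd\omega\geq0$ for every $\omega\geq0$ with $\int\uu\dd\omega=0$. By the Hahn--Banach theorem, $\hs_K-\hs_D\geq\langle x,\uu\rangle$ for some $x$, so after a translation $D\subset K$. Perturbing $\lambda$ into $(1\pm\varepsilon)\lambda$ gives $\int(\hs_K-\hs_D)\dd\omega_\Lambda=0$. This proves existence.

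Given such a pair and a convex $E\subset K$, we have $\int\lambda\rho_E\leq\int\hs_E\dd\omega_\Lambda\leq\int\hs_D\dd\omega_\Lambda=\int\lambda^{-2}$. H\"older's inequality yields $\AP(E)\leq(\int\lambda\rho_E)^{2/3}(\int\lambda^{-2})^{1/3}\leq\int\lambda^{-2}=\AP(D)$.
\end{proof}

The affine arc length of $\partial D$ is $\mathrm ds=\lambda^{-2}\dd\theta$. Therefore $\gamma'=\uu'/\lambda$ and $\gamma''=-\lambda\uu-\lambda'\uu'$, where primes on the right refer to $\theta$. This gives \eqref{eq:mu}, with $\mu$ the image of $\lambda\,\omega_\Lambda$ on $\TT$.

The \emph{gap function} of a compact convex set $E$ is
\[y_E(s):=\min_{x\in E}\det\big(\gamma'(s),x-\gamma(s)\big)=(\hs_D-\hs_E)/\lambda.\]
Thus $w=-y_K$ vanishes on $\supp\mu$, and $E\subset K$ if and only if $y_E\geq-w$. In that case $y_E\geq0$ on $\supp\mu$.

Let $y$ be a Lipschitz function whose derivative has bounded variation, and set $x=\gamma+y\gamma''-y'\gamma'$. By \eqref{eq:mu},
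\begin{equation}\label{eq:gap}
y=\det(\gamma',x-\gamma),\qquad y'=\det(\gamma'',x-\gamma),\qquad \mathrm dx=\gamma'\dd A,\quad\text{where }A:=1-y''-y\mu.
\end{equation}
Here $1$ stands for Lebesgue measure. For fixed $s$, the map $x\mapsto(y,y')$ is affine and preserves area. When $y=y_E$, the point $x(s)$ is, for almost every $s$, the point of $E$ attaining the minimum. In particular, a polygon with edge vectors $a_i\gamma'(\tau_i)$, $a_i>0$, has $A=\sum_ia_i\delta_{\tau_i}$, and
\begin{equation}\label{eq:sum}
\textstyle\sum_ia_i=1-\int y\dd\mu.
\end{equation}

\section{Reduction to a Gaussian integral}\label{sec:red}

In this section $n$ is large, and the positive constants $c,C$ depend only on $K$.

\subsection{The Gaussian integral}

Let $Y$ be a path with $Y'$ equal to $\sigma$ times a Brownian motion. The state $(Y,Y')$ is a Markov process, with transition density
\begin{equation}\label{eq:kernel}
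\varphi^\sigma_T(x,x')=\frac{\sqrt3}{\pi\sigma^2T^2}\exp\left(-\frac1{2\sigma^2}\int_0^T(H'')^2\right).
\end{equation}
Here $H$ is the cubic polynomial with states $x$ at $0$ and $x'$ at $T$. The \emph{bridge} from $x$ to $x'$ is $H$ plus a centered Gaussian process whose law does not depend on $(x,x')$.

Take $\sigma^2=3/(2n)$. Let $\GG$ be the measure on paths indexed by $\TT$ obtained by integrating the law of the bridge of length $1$ from $x$ to $x$ against $\varphi^\sigma_1(x,x)\dd x$. Under $\GG$, the states at the points of any subdivision of $\TT$ have as density the cyclic product of the kernels \eqref{eq:kernel}, and they are joined by independent bridges. The path $t+vs+\sigma\int_0^sB$ closes up when $B_1=0$ and $v=-\sigma\int_0^1B$. Hence
\begin{equation}\label{eq:G}
\GG\text{ is the image of }(\sigma\sqrt{2\pi})^{-1}\dd t\otimes\PP\text{ under }Y=t+\sigma U.
\end{equation}

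Set $W(Y):=2n\int\big(Y+w-\min(Y+w)\big)\dd\mu\geq0$. This is unchanged by adding a constant to $Y$, and
\begin{equation}\label{eq:W}
2n\int Y\dd\mu=W(Y)+2n\mb\min(Y+w).
\end{equation}
Using $\min(Y+w)$ in place of $t$ as the variable of integration, we get
\begin{equation}\label{eq:GK}
\GK:=\int e^{-2n\int Y\mathrm d\mu}\,\one_{\{Y\geq-w\}}\dd\GG=\frac{\EE\,e^{-W(\sigma U)}}{2\mb\sqrt{3\pi n}}.
\end{equation}
Since $2n\sigma=\sqrt{6n}$, Theorem \ref{thm:main} states that
\begin{equation}\label{eq:goal}
\pK\sim\sqrt3\;\BK\,\GK.
\end{equation}
We will use the bound $\GK\geq e^{-Cn^{1/5}}$. It is contained in Proposition \ref{prop:log}, whose proof is independent of the rest of this section.

\subsection{The skeleton of a polygon}

We fix the scales
\[M=\lceil n^{0.35}\rceil,\qquad h=1/M,\qquad N=nh\asymp n^{0.65},\qquad R=n^{0.21},\qquad\delta=\sqrt{R/N}\asymp n^{-0.22}.\]
Errors of size $e^{-cR}$ are negligible compared with $\GK$. Note that $\delta R\asymp n^{-0.01}$ tends to $0$ and dominates $nh^3$, $hR$, $\delta^2$ and $M^2/n$.

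Choose the origin of $\TT$ so that $\mu$ has no atom at a rational point. For $j$ modulo $M$, put $s_j=jh$, $I_j=[s_j,s_{j+1})$ and $\mu_j=\mu(I_j)$. The \emph{skeleton} of a function $y$ is the family of states $(y(s_j),y'(s_j))$. By \eqref{eq:gap} it corresponds to points $\pp_j=x(s_j)\in\RR^2$, and this correspondence preserves Lebesgue measure. We denote by $H$ the function which is cubic on each $I_j$ and has this skeleton.

Let $\Pi$ be the orthogonal projection onto functions that are affine on each $I_j$. It extends to measures, with $\sup_{I_j}|\Pi\nu|\leq C|\nu|(I_j)/h$. Integration by parts gives $H''=\Pi(y'')$.

Let $\Vol$ be $(4n^2/e^2)^n$ times Lebesgue measure on $n$-tuples in convex position, and let $\Z$ denote their convex hull. Then
\[\pK=\BK\,\Vol(\Z\subset K).\]
The skeleton of $\Z$ is that of $y_\Z$, so the $\pp_j$ are vertices of $\Z$. Let $n_j$ be the number of edges of $\Z$ whose direction is $\gamma'(\tau)$ with $\tau\in I_j$. We call a skeleton \emph{good} if
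\[\|H''\|_\infty\leq C_0\delta\qquad\text{and}\qquad\int|H|\dd\mu\leq2R/n.\]

\begin{Lemma}\label{lem:apriori}
If $C_0$ is large enough, the polygons $\Z\subset K$ whose skeleton is not good, or which have some $n_j<N/2$, have measure at most $e^{-cR}$ under $\Vol$.
\end{Lemma}

\begin{proof}
Describe $\Z$ by the vertex $\pp_0$ and its edge vectors $e_1,\dots,e_n$, listed in any order. The $n!$ orderings of the edges match the $n!$ orderings of the vertices, so Lebesgue measure becomes $\mathrm d\pp_0\dd e_1\cdots\mathrm de_{n-1}$, with $e_n=-\sum_{i<n}e_i$.

In the coordinates $e=a\gamma'(\tau)$ we have $\mathrm de=a\dd a\dd\tau$. So $f(e):=4n^2e^{-2na}$ is a probability density, under which $\tau$ is uniform and $2na$ is an independent Gamma variable of shape $2$. With $y=y_\Z$, \eqref{eq:sum} gives
\[\mathrm d\Vol=e^{-2n\int y\,\mathrm d\mu}\prod_{i=1}^nf(e_i)\dd\pp_0\dd e_1\cdots\mathrm de_{n-1}.\]
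If $\Z\subset K$, then $\int y\dd\mu\geq0$ and some $a_i$ is at most $1/n$. At the cost of a factor $n$, we may assume $i=n$. Bounding $f(e_n)$ by $4n^2$, we are left with $Cn^3$ times an expectation over $n-1$ independent edges, the last edge having $a_n\leq1/n$. Consider the conditions
\begin{enumerate}
\item[(a)] $\int y\dd\mu\leq R/n$;
\item[(b)] $\big|A(I)-|I|\big|\leq h\delta$ for all intervals $I$ of length at most $h$;
\item[(c)] $n_j\geq N/2$ for all $j$.
\end{enumerate}
If (a) fails, the exponential weight is at most $e^{-2R}$. For (b), monotonicity reduces us to controlling $O(n^2)$ intervals with endpoints in $\frac1n\mathbb Z$ to precision $h\delta/2$. Bernstein's inequality bounds each failure probability by $Ce^{-cN\delta^2}=Ce^{-cR}$. Condition (c) fails with probability at most $Me^{-cN}$.

Assume (a) and (b). Since $y\geq0$ on $\supp\mu$, we have $\int|y|\dd\mu\leq R/n=h\delta^2$. Integrating by parts and using (b), we see that $H''=\Pi(1-A)-\Pi(y\mu)$ is $O(\delta)$. Integrating $y''-H''$ twice from $s_j$ then gives $\|y-H\|_\infty\leq Ch^2\delta=o(R/n)$. So the skeleton is good.
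\end{proof}

\subsection{The affine perimeter of a good skeleton}

Fix a good skeleton. Write $\gamma'_j=\gamma'(s_j)$ and
\[\pp_{j+1}-\pp_j=u_j\gamma'_j+\tilde u_j\gamma'_{j+1},\qquad d_j=\det(\gamma'_j,\gamma'_{j+1}),\qquad\ell_j=(4u_j\tilde u_jd_j)^{1/3},\qquad F=\sum_j\ell_j.\]
The $j^{th}$ \emph{corner} is the triangle with vertices $\pp_j$, $\pp_j+u_j\gamma'_j$ and $\pp_{j+1}$. Its area is $\ell_j^3/8$. The parabolic arcs
\begin{equation}\label{eq:parabola}
r\in[0,1]\longmapsto\pp_j+(2r-r^2)u_j\gamma'_j+r^2\tilde u_j\gamma'_{j+1}
\end{equation}
bound a convex body $\Sigma$ with the given skeleton; the next lemma shows that $u_j,\tilde u_j>0$. We also set
\[\cQ=n\int(H'')^2,\qquad\Psi=n\int(H'')^3,\qquad\cE=\delta^2\cQ+\delta R.\]

\begin{Lemma}\label{lem:taylor}
Uniformly over good skeletons, the numbers $2u_j$, $2\tilde u_j$, $d_j$ and $\ell_j$ are $h(1+O(\delta))$, we have $\|y_\Sigma-H\|_\infty=O(h^3)$, and
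\begin{equation}\label{eq:taylor}
\log\Big(F^{3n-M}\prod_j(h/\ell_j)^2\Big)=-2n\int H\dd\mu-\frac\cQ3-\frac4{27}\Psi+O(\cE).
\end{equation}
\end{Lemma}

\begin{proof}
Put $\rho_j=\sup_{I_j}|H''|+h\mu_j+h^{-1}\int_{I_j}|H|\dd\mu$. Since $H''$ is affine on $I_j$ and the skeleton is good,
\begin{equation}\label{eq:rho}
\rho_j\leq C\delta,\qquad N\sum_j\rho_j^2\leq C(\cQ+nh^3+R^2/N)\leq C(\cQ+1).
\end{equation}

\emph{Step 1: one corner.} On $I_j$ write $\gamma'=\alpha\gamma'_j+\tilde\alpha\gamma'_{j+1}$, with $\alpha,\tilde\alpha\geq0$. By \eqref{eq:mu},
\[d_j=h(1+O(h\mu_j)),\qquad\alpha=\frac{s_{j+1}-s}h+O(h\mu_j),\qquad\tilde\alpha=\frac{s-s_j}h+O(h\mu_j).\]
Applying \eqref{eq:gap} to $H$ gives $u_j=\int_{I_j}\alpha\,(1-H''-H\mu)=\frac h2(1+O(\rho_j))$, and likewise for $\tilde u_j$. Hence $\ell_j=h(1+O(\rho_j))$.

Let $q=\alpha/u_j+\tilde\alpha/\tilde u_j$. The arc \eqref{eq:parabola} has direction $\gamma'(s)$ at $r=\tilde\alpha/(\tilde u_jq)$, where its velocity is $2\gamma'/q$. Since $\alpha\tilde\alpha'-\alpha'\tilde\alpha=1/d_j$, we find $\mathrm dr/\mathrm ds=4/(\ell_j^3q^2)$. So the measure $A$ of $\Sigma$ has a density $1+g$ with
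\[1+g=(\ell_jq/2)^{-3}\ \text{ on }I_j,\qquad\int_{I_j}(1+g)^{2/3}=\ell_j.\]
Now $\ell_jq/2-1$ is an affine function of size $O(\rho_j)$, up to an error $O(h\mu_j)$. Therefore, on $I_j$,
\begin{equation}\label{eq:g}
g=O(\rho_j),\qquad g-\Pi g=O(\rho_j^2+h\mu_j).
\end{equation}

\emph{Step 2: comparison with $H$.} Let $y=y_\Sigma$. By \eqref{eq:gap}, $y''=-g-y\mu$, so
\begin{equation}\label{eq:H}
H''=-\Pi g-\Pi(y\mu).
\end{equation}
The function $y-H$ and its derivative vanish at $s_j$. Its second derivative is $-(g-\Pi g)-(y\mu-\Pi(y\mu))$. Thus
\[\|y-H\|_\infty\leq Ch\big(h\delta^2+h^2+R/n+\|y-H\|_\infty\big).\]
This gives $\|y-H\|_\infty=O(h^3)$, and then $\int|y|\dd\mu\leq3R/n$.

\emph{Step 3: expansion.} Taylor's formula gives
\[3n(F-1)=2n\int g-\frac n3\int g^2+\frac{4n}{27}\int g^3+O\Big(n\int g^4\Big).\]
We estimate each term with \eqref{eq:rho}--\eqref{eq:H}. First, $n\int g=-n\int y\dd\mu=-n\int H\dd\mu+O(nh^3)$. Next,
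\[n\int g^4+n\int(g-\Pi g)^2\leq CN\sum_j(\rho_j^4+h^2\mu_j^2)=O(\cE),\qquad
\Big|n\int(\Pi g)^2-\cQ\Big|\leq Cn\delta\int|y|\dd\mu=O(\delta R).\]
By orthogonality, $n\int g^2=\cQ+O(\cE)$. Finally,
\[\Big|n\int g^3+\Psi\Big|\leq Cn\delta^2\int|g+H''|\leq Cn\delta^2\Big(h\sum_j\rho_j^2+h^2+\frac Rn\Big)=O(\cE).\]
So $3n(F-1)$ equals the right-hand side of \eqref{eq:taylor}.

Since $|\Psi|\leq C\delta\cQ$ and $\cQ\leq Cn\delta^2$, it follows that $|F-1|\leq C(R+\cQ)/n$, and that $n(F-1)^2$ and $M|F-1|$ are $O(\cE)$. Also $\sum_j\log(\ell_j/h)=M(F-1)+O(\sum_j\rho_j^2)=O(\cE)$. This proves \eqref{eq:taylor}.
\end{proof}

\subsection{The distribution of the skeleton}

Given a good skeleton and the $n_j$, the polygon $\Z$ consists of one arbitrary convex chain in each corner. The $m=n_j$ edges of the $j^{th}$ chain are
\begin{equation}\label{eq:edges}
\xi_iu_j\gamma'_j+\tilde\xi_i\tilde u_j\gamma'_{j+1},\qquad\xi_i,\tilde\xi_i>0,\qquad\textstyle\sum_i\xi_i=\sum_i\tilde\xi_i=1,
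\end{equation}
sorted by direction. As in \cite{BRSZ}, these chains therefore have volume $(\ell_j^3/4)^{m-1}/((m-1)!^2\,m!)$, and a uniform chain is obtained from two independent uniform points $\xi,\tilde\xi$ of the simplex.

\begin{Lemma}\label{lem:density}
Restrict $\Vol$ to the event that all $n_j\geq N/2$. On good skeletons, the density of the skeleton under this measure with respect to its distribution under $\GG$ lies between
\[\sqrt3\,e^{-2n\int H\mathrm d\mu-\bar\cE}\quad\text{and}\quad\sqrt3\,e^{-2n\int H\mathrm d\mu+\bar\cE},\qquad\text{where }\bar\cE:=|\Psi|+C_1\cE\]
and $C_1$ is a constant.
\end{Lemma}

\begin{proof}
The density with respect to Lebesgue measure is
\[n!\Big(\frac{4n^2}{e^2}\Big)^n\sum_{\substack{\sum n_j=n\\ n_j\geq N/2}}\ \prod_j\frac{(\ell_j^3/4)^{n_j-1}}{(n_j-1)!^2\,n_j!}.\]
Stirling's formula gives $(m-1)!^2m!=2\pi\sqrt3\;27^{-m}(3m-1)!\,(1+O(1/m))$. Up to a factor $1+O(M/N)$, the sum is therefore
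\[\Big(\frac{27}4\Big)^n\prod_j\frac2{\sqrt3\,\pi\ell_j^2}\cdot\frac{F^{3n-M}}{(3n-M)!}\cdot P.\]
Here $P$ is the probability that a multinomial vector with $3n-M$ trials and parameters $\ell_j/F$ has all its entries congruent to $-1$ modulo $3$ and at least $3N/2-1$.

The last condition fails with probability at most $Me^{-cN}$. The congruences have probability
\[3^{-M}\sum_\zeta\Big(\prod_j\zeta_j\Big)\Big(\sum_j\zeta_j\ell_j/F\Big)^{3n-M},\]
where $\zeta$ runs over the $M$-tuples of cube roots of unity. The three constant tuples contribute $1$ each to the sum. For the others, $|\sum_j\zeta_j\ell_j/F|\leq1-ch$. Since $M=o(N)$, we get $P=3^{1-M}(1+O(e^{-cN}))$.

Now $(3n-M)!=(3n)!\,(3n)^{-M}(1+O(M^2/n))$. By Stirling's formula again, the density equals
\[\sqrt3\,\big(1+O(M^2/n)\big)\Big(\frac{2n}{\sqrt3\,\pi h^2}\Big)^MF^{3n-M}\prod_j(h/\ell_j)^2.\]
By \eqref{eq:kernel}, the skeleton has density $(2n/(\sqrt3\pi h^2))^Me^{-\cQ/3}$ under $\GG$. Lemma \ref{lem:taylor} concludes the proof.
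\end{proof}

\begin{Lemma}\label{lem:fluct}
Let $\eta=n^{-1.01}$. Given a good skeleton and numbers $n_j\geq N/2$, for every $r\geq\eta$ the event $\|y_\Z-H\|_\infty\geq r$ has conditional probability at most $\exp(-n^{0.02}r/\eta)$.
\end{Lemma}

\begin{proof}
Let $s\in I_j$. Put $a=d_j\alpha\tilde u_j/h^2$ and $\tilde a=d_j\tilde\alpha u_j/h^2$; both lie in $[0,1]$. Minimizing $\det(\gamma'(s),\cdot)$ along the chain \eqref{eq:edges} and along the arc \eqref{eq:parabola} gives
\[y_\Sigma(s)-y_\Z(s)=h^2\Big(\sum_{i=1}^m(\tilde a\xi_i-a\tilde\xi_i)^+-\frac{\tilde a^2}{a+\tilde a}\Big).\]
Write $\xi_i=E_i/\sum E_l$ and $\tilde\xi_i=\tilde E_i/\sum\tilde E_l$ with independent standard exponential variables. We have $\EE(\tilde aE_1-a\tilde E_1)^+=\tilde a^2/(a+\tilde a)$. Apply Bernstein's inequality to $\sum E_i$, $\sum\tilde E_i$ and $\sum(\tilde aE_i-a\tilde E_i)^+$. The bracket, which lies in $[-1,1]$, exceeds $x$ in absolute value with probability at most $Ce^{-cmx^2}$.

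The bracket is Lipschitz in $(a,\tilde a)$ with an absolute constant. A union bound over a net of $m^2$ points, and then over $j$, gives
\[\PP(\|y_\Z-y_\Sigma\|_\infty\geq r/2)\leq Cn^2\exp(-cNr^2/h^4).\]
It remains to note that $N\eta^2/h^4\asymp n^{0.03}$ and $\|y_\Sigma-H\|_\infty=O(h^3)=o(\eta)$.
\end{proof}

The last lemma disposes of the error terms on the Gaussian side.

\begin{Lemma}\label{lem:gauss}
Let $H$ be associated with the skeleton of $\sigma U$, and let $\cB=\{\|H''\|_\infty\leq C_0\delta\}$. For some constant $C_2$,
\[\PP(\cB^c)\leq e^{-cR},\qquad\EE\big[e^{\bar\cE};\ \cB,\ \bar\cE>C_2\delta R\big]\leq e^{-R},\qquad\EE\,e^{-W(H)}\sim\EE\,e^{-W(\sigma U)}.\]
\end{Lemma}

\begin{proof}
We have $H''=\sigma\Pi(\mathrm db)$. Split $\TT$ into two arcs, each a union of at most $2M/3$ cells $I_j$. On each arc, the law of $\mathrm db$ has density at most $\sqrt3$ with respect to that of white noise.

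For white noise the cells are independent, and $H''$ on $I_j$ is $N^{-1/2}$ times a linear function of a standard Gaussian vector $\xi\in\RR^2$. This gives the first bound, because $N\delta^2=R$. The contributions of $I_j$ to $\cQ$ and $\Psi$ are $\cQ_j=\frac32|\xi|^2$ and $\Psi_j$, which is $N^{-1/2}$ times a fixed cubic form in $\xi$. Let $\hat\Psi_j$ be $\Psi_j$ if $\sup_{I_j}|H''|\leq C_0\delta$, and $0$ otherwise. It is symmetric, and $|\hat\Psi_j|\leq C_0\delta\cQ_j$. For small $c$, therefore,
\[\EE\,e^{\pm c\hat\Psi_j/\delta}\leq1+\delta^{-2}\,\EE\big[\Psi_j^2e^{cC_0\cQ_j}\big]\leq1+C/R,\qquad\EE\,e^{c\delta\cQ_j}\leq1+C\delta.\]
Both $M/R$ and $\delta M$ are $o(R)$. Returning to $\mathrm db$ by the Cauchy--Schwarz inequality, we obtain $\EE[e^{c\bar\cE/\delta};\cB]\leq e^{CR}$ for some smaller $c$. The second bound follows by Markov's inequality.

Finally, $\sigma U-H$ is independent of $H$. It consists of $M$ independent copies of a fixed continuous Gaussian process, multiplied by $\sigma h^{3/2}$. As $n\sigma h^{3/2}\asymp n^{-0.025}$, we have $\EE\exp(\pm4n\mb\|\sigma U-H\|_\infty)\to1$. The functional $W$ is $4n\mb$-Lipschitz for the uniform norm, which gives the third claim.
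\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}:}

For a good skeleton, let $\Delta=\min(H+w)$, and let $p$ be the probability that $\Z\subset K$ given this skeleton and the event that all $n_j\geq N/2$. Since $\Z\subset K$ means $y_\Z\geq-w$, Lemma \ref{lem:fluct} gives
\begin{equation}\label{eq:p}
p\geq1-e^{-n^{0.02}}\ \text{ if }\Delta\geq\eta,\qquad p\leq e^{-n^{1.03}|\Delta|}\ \text{ if }\Delta\leq-\eta.
\end{equation}
By Lemmas \ref{lem:apriori} and \ref{lem:density} and by \eqref{eq:W}, $\Vol(\Z\subset K)$ lies, up to an error $e^{-cR}$, between the two numbers
\[\sqrt3\int_{\text{good}}e^{-W(H)\pm\bar\cE}\,e^{-2n\mb\Delta}\,p\dd\GG.\]
We use \eqref{eq:G}, and integrate over $\Delta$ in place of $t$. The quantities $W(H)$ and $\bar\cE$ do not depend on $t$.

For the upper bound, \eqref{eq:p} and $n\eta\to0$ show that $\int e^{-2n\mb\Delta}p\dd\Delta\leq(1+o(1))/(2n\mb)$. For the lower bound, we keep only the skeletons in $\cB$ with $W(H)\leq R$ and $\eta\leq\Delta\leq R/(n\mb)$. They are good, because $H\geq0$ on $\supp\mu$ and $\int H\dd\mu\leq2R/n$ by \eqref{eq:W}. Over this range, the integral in $\Delta$ is $(1-o(1))/(2n\mb)$. Hence
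\[(1-o(1))\,\EE\big[e^{-W(H)-\bar\cE};\cB,\,W(H)\leq R\big]\leq2\mb\sqrt{\pi n}\;\Vol(\Z\subset K)\leq(1+o(1))\,\EE\big[e^{-W(H)+\bar\cE};\cB\big]+e^{-cR}.\]
By Lemma \ref{lem:gauss} and $\delta R\to0$, both sides equal $(1+o(1))\,\EE e^{-W(\sigma U)}+O(e^{-cR})$. The last error is negligible, since $\EE e^{-W(\sigma U)}\geq e^{-Cn^{1/5}}$ and $R=n^{0.21}$.\hfill$\square$

\section{The second term for a general convex body}\label{sec:second}

By \eqref{eq:goal}, Theorem \ref{thm:second} follows from the next statement.

\begin{Proposition}\label{prop:log}
For every convex body $K$, $\ \log\GK=-\epsilon_0\Theta(K)(6n)^{1/5}+o(n^{1/5})$.
\end{Proposition}

\subsection{Transfer operators}

Let $\EE_{x,x'}$ refer to the bridge of length $T$ with $\sigma=1$. For a finite measure $\nu\geq0$ on $[0,T]$, define two kernels on $\RR^2$:
\begin{align*}
G_T[\nu](x,x')&=\varphi^1_T(x,x')\,\EE_{x,x'}\big[e^{-\int Y\mathrm d\nu};\ Y>0\text{ on }[0,T]\big],\\
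\bar G_T[\nu](x,x')&=\varphi^1_T(x,x')\,\EE_{x,x'}\big[e^{-\int Y\mathrm d\nu};\ Y\geq0\text{ on }\supp\nu\big].
\end{align*}
They are bounded by the doubly stochastic kernel $\varphi_T^1$, so they define contractions of $L^2(\RR^2)$. The operators $S^k_T:=G_T[k\,\Leb]$ form a semigroup in $T$.

The first kernel is positive on $\HH\times\HH$, where $\HH=(0,\infty)\times\RR$, because a bridge has positive probability of staying uniformly close to any smooth path with the same end states. By Fatou's lemma, it is lower semicontinuous in $(x,x',\nu)$, for the total variation norm on $\nu$. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm of an operator.

\begin{Lemma}\label{lem:HS}
Let $k>0$. For $\nu$ close enough to $k\,\Leb$ in total variation, $\bar G_T[\nu](x,x')\leq Ce^{-c(|x|+|x'|)}$. Moreover $\|\bar G_T[\nu]-S_T^k\|_2\to0$ as $\nu\to k\,\Leb$.
\end{Lemma}

\begin{proof}
Write the bridge as $Y=H+Y^\circ$, with $H$ cubic. Norms on cubic polynomials are equivalent, so on the event defining $\bar G_T[\nu]$,
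\[\textstyle\int Y\dd\nu=\int|Y|\dd\nu\geq c(|x|+|x'|)-C\|Y^\circ\|_\infty.\]
This gives the bound. Adding the same constant to both end heights shifts $Y$ by that constant. So, for almost every $(x,x')$, we have $\min Y\neq0$ almost surely. As $\nu\to k\,\Leb$, the support of $\nu$ eventually meets any given open interval. Hence the kernels converge almost everywhere, and dominated convergence applies.
\end{proof}

We use Jentzsch's theorem \cite[Theorem V.6.6]{Schae}. If a compact integral operator on $L^2$ has an almost everywhere positive kernel, then its spectral radius is a positive simple eigenvalue, with positive left and right eigenfunctions, and the rest of its spectrum lies in a smaller disk. For $S^k_1$ on $L^2(\HH)$, call this eigenvalue $r_k$. Call the right and left eigenfunctions $\psi_k$ and $\psi_k^*$, normalized by $\|\psi_k\|=\langle\psi_k^*,\psi_k\rangle=1$, and set $P_k=\psi_k\otimes\psi_k^*$.

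\begin{Lemma}\label{lem:spec}
The limit \eqref{eq:eps} exists, is positive and finite, and $r_k=e^{-\epsilon_0k^{2/5}}$ for $k>0$. As the integer $T$ tends to infinity, $r_k^{-T}S^k_T\to P_k$ in Hilbert--Schmidt norm and uniformly as a kernel. The functions $\psi_k,\psi_k^*$ are bounded below by positive constants on compact subsets of $\HH$.
\end{Lemma}

\begin{proof}
Convergence in operator norm follows from the spectral gap. We then write $S^k_T=S^k_1S^k_{T-2}S^k_1$ and use the bound of Lemma \ref{lem:HS}. This gives the two stated convergences, and also
\[\int S_T^k(x,x')\dd x'\sim r_k^T\psi_k(x)\int\psi_k^*.\]
The function $\psi_k=r_k^{-1}S^k_1\psi_k$ is positive, lower semicontinuous and integrable on $\HH$, and so is $\psi_k^*$. Since $r_k\int\psi_k=\int S_1^k\psi_k<\int\psi_k$, we have $r_k<1$.

The integral $\int S^k_T(x,x')\dd x'$ is monotone in $T$, so its exponential rate along real $T$ is also $\log r_k$. For $k=1$ this is \eqref{eq:eps}. The scaling $Y(t)\mapsto k^{3/5}Y(k^{-2/5}t)$ gives $\log r_k=k^{2/5}\log r_1$.
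\end{proof}

\subsection{Cutting the circle into blocks}\label{sec:blocks}

Fix an integer $T\geq1$, and set
\[J=\lfloor(6n)^{1/5}/T\rfloor,\qquad\tau=1/(JT),\qquad c_n=\sqrt{6n\tau^5}\to1.\]
For $0\leq j<J$, define $\nu_j(E)=c_n\tau^{-1}\mu(\tau(jT+E))$ for $E\subset[0,T)$. Substitute $Y(s)=\sigma\tau^{3/2}\hat Y(s/\tau)$ in \eqref{eq:GK}. Since $w\geq0$, with equality on $\supp\mu$, we get
\begin{equation}\label{eq:trace}
\Tr\prod_{j=0}^{J-1}G_T[\nu_j]\ \leq\ \GK\ \leq\ \Tr\prod_{j=0}^{J-1}\bar G_T[\nu_j],
\end{equation}
where $\Tr$ denotes the cyclic integral of the kernels. Let $j(s)$ be the index of the block containing $s\in\TT$. By Lebesgue's differentiation theorem, for almost every $s$,
\begin{equation}\label{eq:leb}
\nu_{j(s)}\longrightarrow k(s)\,\Leb\quad\text{in total variation as }n\to\infty.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:log}]
\emph{Upper bound.} By \eqref{eq:GK}, $\GK\leq1$ for large $n$, so we may assume $\Theta(K)>0$. Fix two points at which \eqref{eq:leb} holds with $k(s)>0$. By Lemma \ref{lem:HS}, the operators of their blocks have bounded Hilbert--Schmidt norms. Hence $\GK\leq C\prod_j\|\bar G_T[\nu_j]\|$, the product of operator norms being over the other blocks.

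All these norms are at most $1$, and each block has length $\tau T$. Fatou's lemma, \eqref{eq:leb} and Lemma \ref{lem:HS} give
\[\liminf_{n\to\infty}-\frac{\log\GK}{(6n)^{1/5}}\geq\int_{\{k>0\}}-\frac1T\log\|S_T^{k(s)}\|\dd s.\]
Let $T\to\infty$. By Lemma \ref{lem:spec} and Fatou's lemma again, the left-hand side is at least $\epsilon_0\Theta(K)$.

\emph{Lower bound.} Fix $\varepsilon>0$ and a compact rectangle $V\subset(0,\varepsilon)\times\RR$ of positive area. Put $\beta_T[\nu]=\Area(V)\inf_{V\times V}G_T[\nu]$, which is lower semicontinuous in $\nu$. By \eqref{eq:trace}, $\GK\geq\prod_j\beta_T[\nu_j]$.

Consider only the paths that stay in $(0,\varepsilon)$ and have their state in $V$ at integer times. They give, for every $\nu$ of total mass $|\nu|$,
\[\beta_T[\nu]\geq e^{-C_\varepsilon T-\varepsilon|\nu|},\]
where $C_\varepsilon<\infty$ depends neither on $T$ nor on $\nu$. Thus $f_T[\nu]:=T^{-1}(-\log\beta_T[\nu]-\varepsilon|\nu|)$ is upper semicontinuous and at most $C_\varepsilon$. Since $\sum_j|\nu_j|=c_n\mb/\tau$, the reverse Fatou lemma and \eqref{eq:leb} give
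\[\limsup_{n\to\infty}-\frac{\log\GK}{(6n)^{1/5}}\leq\varepsilon\mb+\int_\TT f_T[k(s)\Leb]\dd s.\]
By Lemma \ref{lem:spec}, $\limsup_Tf_T[k\,\Leb]\leq\epsilon_0k^{2/5}$ for $k>0$. This also holds for $k=0$, because $\beta_T[k\,\Leb]$ decreases with $k$. Let $T\to\infty$, using the reverse Fatou lemma once more, and then let $\varepsilon\to0$.
\end{proof}

\section{Ovals, polygons and typical bodies}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
If $\partial K$ is $C^5$ with positive curvature, its affine curvature is $\lambda^3(\lambda''+\lambda)$, where $\lambda=\rho_K^{-1/3}$. When this is positive, $\lambda$ is a support function and Lemma \ref{lem:dual} holds with $D=K$. So the hypothesis on $\mu$ is satisfied.

Under this hypothesis $w=0$, and the left inequality of \eqref{eq:trace} is an equality. By Lemma \ref{lem:HS} and dominated convergence, $G_T[\phi\dd t]$ is a $C^1$ function of the positive potential $\phi\in C[0,T]$, for the norm $\|\cdot\|_2$. By perturbation theory for an isolated simple eigenvalue \cite{Kato}, $\psi_k$ and $\psi_k^*$ are $C^1$ in $k$. The operator $r_k^{-1}S_1^k-P_k$ is continuous in $k$ and has spectral radius less than $1$. By compactness, we can fix $T$ so that $\|r_k^{-T}S_T^k-P_k\|_2\leq1/4$ for all $k$ in a neighbourhood of the range of $k(\cdot)$.

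Put $k_j=c_nk(j/J)$ and $A_j=r_{k_j}^{-T}G_T[\nu_j]$. The density of $\nu_j$ is $k_j+(k_{j+1}-k_j)t/T+o(1/J)$, uniformly in $j$ and $t$, and $k_{j+1}-k_j=O(1/J)$. Hence
\[\alpha_j:=\langle\psi^*_{k_j},A_j\psi_{k_{j+1}}\rangle=1+(k_{j+1}-k_j)\chi(k_j)+o(1/J)\]
for a continuous function $\chi$ of one variable. As $k_J=k_0$, the sum $\sum_j(k_{j+1}-k_j)\chi(k_j)$ differs by $o(1)$ from the integral of $\chi$ along a closed path in $\RR$. This integral is $0$, so $\prod_j\alpha_j\to1$.

Write $P_j=P_{k_j}$ and $P'_j=I-P_j$. Then $P_jA_jP_{j+1}=\alpha_j\,\psi_{k_j}\otimes\psi^*_{k_{j+1}}$, and for large $n$
\[\|P_jA_jP'_{j+1}\|_2+\|P'_jA_jP_{j+1}\|_2\leq C/J,\qquad\|P'_jA_jP'_{j+1}\|_2\leq1/2.\]
Insert $P_j+P'_j$ before each $A_j$ in $\Tr\prod_jA_j$ and expand. The term containing only $P$'s is $\prod_j\alpha_j$. The term containing only $P'$'s is at most $2^{-J}$ in modulus.

In any other term, each run of $P$'s gives a rank-one operator of bounded norm, since $|\alpha_j|\leq1+C/J$. A term with $i\geq1$ runs of $P'$'s, of lengths $l_1,\dots,l_i$, is thus at most $(C/J^2)^i\,2^{-l_1-\dots-l_i}$ in modulus. There are at most $J^i$ choices for the starting points of these runs, so all these terms add up to $O(1/J)$. Therefore
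\[\GK\sim\prod_jr_{k_j}^T=\exp\Big(-\epsilon_0Tc_n^{2/5}\sum_jk(j/J)^{2/5}\Big).\]
The function $k^{2/5}$ is $C^1$ and periodic, so the last sum is $J\,\Theta(K)+o(1)$. Since $TJc_n^{2/5}=(6n)^{1/5}$, the result follows from \eqref{eq:goal}. For the disk, $\gamma'''=-4\pi^2\gamma'$ and $\AP^3/\Area=8\pi^2$, which gives \eqref{eq:disk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polygon}]
The boundary of $\Dom(K)$ is $C^1$, so it contains no vertex of $K$. For $s\in\cT$, the point $\gamma(s)$ is therefore interior to a side of $K$. Taking for $x$ the endpoints of that side in the definition of $w$, we obtain $w\geq c\operatorname{dist}(\cdot,\cT)$. Consequently, for paths with $\|Y'\|_\infty\leq c$, the constraint $Y\geq-w$ is equivalent to $Y\geq0$ on $\cT$.

In \eqref{eq:GK}, condition on $Y(t_j)=z_j/(2n)$ for $1\leq j\leq\kappa$, with $z\in\RR_+^\kappa$. By \eqref{eq:G}, the conditioned path is $\sigma U^\circ+O(|z|/n)$ in $C^1$ norm. Here $U^\circ$ is $U-U(t_1)$ conditioned to vanish at all the $t_j$. Its values on $\cT\setminus\supp\mu$ form a non-degenerate Gaussian vector, and $1/n=o(\sigma)$. So the conditional probability of $Y\geq-w$ tends to $\varpi>0$.

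By \eqref{eq:G} again, the density of $(Y(t_j))_j$ under $\GG$ at $z/(2n)$ is at most its value at $0$, and is equivalent to it. By \eqref{eq:kernel}, this value is
\[\int_{\RR^\kappa}\prod_j\varphi^\sigma_{l_j}\big((0,v_j),(0,v_{j+1})\big)\dd v=\prod_j\frac{\sqrt3}{\pi\sigma^2l_j^2}\cdot\frac{(2\pi\sigma^2)^{\kappa/2}}{\sqrt{\det Q}}.\]
The remaining integral is $(2n)^{-\kappa}\int e^{-\sum m_jz_j}\dd z=\prod_j(2nm_j)^{-1}$. By dominated convergence,
\[\GK\sim\frac{\varpi\,(\pi n)^{-\kappa/2}}{\sqrt{\det Q}\,\prod_jm_jl_j^2},\]
and we conclude with \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:baire}]
The functional $\AP^*$ is monotone, homogeneous and translation invariant, hence continuous. So $\pK/\BK$ is continuous in $K$ for each $n$. By Baire's theorem, it is enough to show that each inequality holds, for all large $n$, on a dense set of bodies. For the first one we take polygons and apply Theorem \ref{thm:polygon}. For the second one, by Theorem \ref{thm:second}, it suffices to show that the bodies with $\Theta>0$ are dense.

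Let $K$, $D$, $\lambda$ be as in Lemma \ref{lem:dual}. Convolve $\lambda$ with a smooth probability density supported in $[-\varepsilon,\varepsilon]$, and add the function $\langle x_\varepsilon,\uu\rangle$ for which the result $\lambda_\varepsilon>0$ minimizes $\int\lambda_\varepsilon^{-2}$. Since $\int\uu\lambda^{-3}=0$, strict convexity gives $x_\varepsilon\to0$. Thus $\lambda_\varepsilon$ is a smooth support function which tends to $\lambda$, and $\int\uu\lambda_\varepsilon^{-3}=0$. Choose bodies $D_\varepsilon\to D$ with length measures $\lambda_\varepsilon^{-3}\dd\theta$, and set
\[K_\varepsilon=\operatorname{conv}(K\cup D_\varepsilon)\cap\big\{x:\ \langle x,\uu(\theta)\rangle\leq\hs_{D_\varepsilon}(\theta)\text{ for all }\theta\in\supp(\lambda_\varepsilon''+\lambda_\varepsilon)\big\}.\]
Each such $\theta$ is within $\varepsilon$ of $\supp\omega_\Lambda$, where $\hs_K=\hs_D$. Hence $K_\varepsilon\to K$. By Lemma \ref{lem:dual}, $\Dom(K_\varepsilon)=D_\varepsilon$. Its affine curvature is absolutely continuous and nonzero, so $\Theta(K_\varepsilon)>0$.
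\end{proof}

\end{document}
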